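# Hecke orbits are $p$-adically nowhere dense in the basic and ordinary loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** A folklore conjecture, formulated by Yu Fu, predicts that the Hecke orbit of a subvariety of positive codimension in a Shimura variety is $p$-adically nowhere dense. For every Shimura variety of Hodge type, every prime $p$ and every such subvariety, we prove the conjecture on the basic locus and on the ordinary locus. For prime-to-$p$ Hecke orbits we prove it everywhere. As a consequence, for $g\ge4$ a $p$-adically open dense set of abelian $g$-folds with supersingular, or with ordinary, reduction contains nothing isogenous to a Jacobian.

## 1. Introduction

Fix a prime $p$ and put $C=\mathbb C_p$, with $v(p)=1$. Let $(G,X)$ be a Shimura datum of Hodge type. Let $S$ be the associated Shimura variety at a neat level, base changed to $C$, and put $d=\dim S$. For a closed subvariety $Z\subset S$, set
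$$\mathrm{HO}(Z)=\bigcup_{h\in G(\mathbb A_f)}T_h(Z)(C),\qquad \mathrm{HO}^p(Z)=\bigcup_{h\in G(\mathbb A_f^p)}T_h(Z)(C).$$

**Conjecture** ([F1, Conjecture 1.3], [F2]). *If $\dim Z<d$, then $\mathrm{HO}(Z)$ is nowhere dense in $S(C)$.*

### Previous results

Maulik and Poonen [MP] proved that Picard jumping loci are nowhere dense in families with good reduction. On the good reduction locus, this covers subvarieties along which the Picard number jumps.

As evidence for the conjecture, Fu [F1] showed that large $p$-adic monodromy is an open dense condition on the points over a fixed discretely valued field in a Hodge–Newton irreducible residue disc. With the same conjecture as one motivation, Chen [Ch] determined the monodromy groups of supersingular abelian surfaces over $\mathbb Q_p$. Monodromy, however, need not distinguish a Hodge generic $Z$ from $S$.

For arbitrary $Z$, the best previous result is due to Fu [F2]. She proved the conjecture for Varshavsky's unitary Shimura varieties, which are globally uniformized by products of Drinfeld spaces, and for related PEL varieties. The proof rests on compactness, and its local ingredient is false without quasi-compactness [F3]. That compactness fails already for the supersingular locus of $\mathcal A_g$.

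### New results

Fix a Hodge embedding, and let $A_y$ be the abelian variety at $y\in S(C)$. We use two open subsets of $S(C)$.

* $S^{\rm ord}$ is the set where $A_y$ has good ordinary reduction.
* $S^{\rm bas}$ is the set where $A_y$ has good reduction and its Newton cocharacter is central in $G$. For Siegel varieties this is the locus of supersingular reduction.

**Theorem.** *Let $Z\subset S$ be a closed subvariety with $\dim Z<d$.*

**(A)** *$\mathrm{HO}(Z)$ is nowhere dense in $S^{\rm bas}$.*

**(B)** *$\mathrm{HO}(Z)$ is nowhere dense in $S^{\rm ord}$.*

**(C)** *$\mathrm{HO}^p(Z)$ is nowhere dense in all of $S(C)$, including the locus of bad reduction.*

There is no hypothesis on $p$, on the level at $p$, or on the ramification of $G$. The subvariety $Z$ need not be defined over $\overline{\mathbb Q}_p$.

The full conjecture follows whenever $S(C)=S^{\rm bas}\cup S^{\rm ord}$. This includes the Drinfeld-uniformized varieties of Hodge type, all of whose points are basic. We do not prove the conjecture in general. What remains is the effect of Hecke operators at $p$ on the other Newton strata and on the locus of bad reduction.

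**Corollary.** *Let $g\ge4$. The ordinary locus and the supersingular locus of $\mathcal A_g(C)$ each contain a dense open set of abelian varieties that are not isogenous to any Jacobian.*

*Proof.* Add a level structure, and let $Z$ be the closed Torelli locus. If $A_y$ has Picard number one, any isogeny to a Jacobian respects the polarizations up to a scalar, so it puts $y$ in $\mathrm{HO}(Z)$. The points of good reduction with larger Picard number are nowhere dense [MP, Theorem 1.7]. Now apply (A) and (B). ∎

So a congruence modulo a power of $p$ can forbid an isogeny to a Jacobian. As Fu anticipated, this gives a purely $p$-adic proof that such abelian varieties exist over $\overline{\mathbb Q}$ (see [CO, Ts, MZ, ST]).

### Method

For (A) and (B), suppose that points $y_n\in\mathrm{HO}(Z)$ tend to a point with $d$ independent irrational valuations. The isogenous points $x_n\in Z$ may escape to the boundary of their residue discs at several incomparable speeds. After tilting, each speed can be normalized by a large power of Frobenius. We recover $d$ independent valuations from the resulting limits, and this forces $\dim Z\ge d$.

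Tilting was applied to ordinary CM points by Qiu [Qi]. Serre–Tate coordinates were used to control $p$-power isogenies by Shankar and Tsimerman [ST]. Lemma 2.1 is in the spirit of Hrushovski's work on difference fields [Hr].

### Conventions

Put $W=W(\overline{\mathbb F}_p)$ and $K_0=W[1/p]$. The theorem is unaffected by shrinking the level. We may therefore assume there is a finite unramified map $\iota:S\to\mathcal A_C$, where $\mathcal A/W$ is a principally polarized Siegel moduli scheme with full level at least $3$ and prime to $p$. We also write $Z$ for $\iota(Z)$.

Let $V$ be the symplectic representation of $G_{\mathbb Q_p}$. We identify $V_pA_y$ with $V$ compatibly with the Hodge tensors, and ignore Tate twists. The Hodge–Tate subspace $\operatorname{Lie}A_y\subset V\otimes C$ is then the weight one space of a cocharacter of $G_C$. This cocharacter lies in a fixed conjugacy class and has weights $0,1$ on $V$. Such subspaces form a flag variety $\mathrm{Fl}$ of dimension $d$ [CS, §2].

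## 2. Limits and ranks

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and the words "almost all" refer to it, and we freely restrict to almost all indices. A sequence $a=(a_n)$ in a set $E$ defines an element of the ultrapower ${}^*E$. An element of ${}^*\mathbb R$ is *finite* if its limit is real, and *infinitesimal* if its limit is $0$.

Put $R^+=\prod_n\mathcal O_C$ and $R=R^+[1/p]$. Let $\Omega$ be the quotient of $R$ by the sequences with limit $0$, and write $\bar a$ for the image of $a$. Then $\Omega$ is a complete algebraically closed extension of $C$, with $v(\bar a)=\lim v(a_n)$. The ring $R$ is perfectoid. The same construction applied to $C^\flat$ gives the tilts $R^\flat$ and $\Omega^\flat$.

An *intermediate field* is a complete algebraically closed field $L$ with $C\subset L\subset\Omega$. Its *rank* is $\dim_{\mathbb Q}v(L^\times)/\mathbb Q$. We use two forms of Abhyankar's inequality.

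**(A1)** An extension of valued fields of transcendence degree $e$ raises the rational rank of the value group by at most $e$. Completion does not change it.

**(A2)** Let $E$ be a complete valued field, possibly trivially valued. Suppose that adjoining $u=(u_1,\dots,u_e)$ raises the rational rank by $e$. Then no nonzero power series over $E$, convergent on a closed polydisc containing $u$, vanishes at $u$. This is [Be, Lemma 2.5.2] applied to the zero locus.

Call an $\Omega$-point of a $C$-variety $Y$ *generic* if the smallest intermediate field over which it is defined has rank $\dim Y$. By (A1), a generic point lies on no subvariety of smaller dimension, and dominant maps of irreducible varieties preserve genericity.

Every dense subset of a coordinate polydisc contains a sequence with generic limit. It suffices to let the valuations of the coordinates tend to real numbers that are $\mathbb Q$-independent modulo $\mathbb Q$.

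For a positive infinite $m\in{}^*\mathbb Z$, define a ring homomorphism
$$\rho_m:R^+\to R^+/p=R^{\flat+}/p^\flat\to\mathcal O_{\Omega^\flat},$$
where the last map is $b\mapsto\overline{b^{p^m}}$. It satisfies $v(\rho_m a)=\lim p^{m_n}v(a_n)$.

**Lemma 2.1.** *Let $x\in\mathcal A(R^+)$ be a sequence of points of $Z$ with good reduction, and let $m_1,\dots,m_k$ be positive infinite integers. There is an intermediate field $L$ of rank at most $\dim Z$ such that $\bar x$ is defined over $L$ and every $\rho_{m_i}(x)$ is defined over $L^\flat$.*

*Proof.* Put $e=\dim Z$, and let $c_j\in R^+$ be the coordinates of $x$ in an affine chart. Choose $t_1,\dots,t_e\in R^{\flat+}$ such that all $\bar c_j$ are algebraic over $C(\bar t_1^\sharp,\dots,\bar t_e^\sharp)$. Let $F$ be the algebraic closure of $\mathbb F_p(p^\flat,t_1,\dots,t_e)$ in ${}^*C^\flat$.

For an algebraically closed field $F'\subset{}^*C^\flat$, let $[F']\subset\Omega^\flat$ be the closure of the set of limits of its bounded elements. This is a complete algebraically closed field. The field $[F]$ contains $C^\flat$, and its untilt contains all the $\bar c_j$. Hence there are $b_j\in F$ with $v(c_j-b_j^\sharp)\ge1/2$. For every positive infinite $m$ we then have $\rho_m(c_j)=\overline{b_j^{p^m}}$.

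The $m_i$ generate a free subgroup of the torsion-free group ${}^*\mathbb Z/\mathbb Z$. Lift a basis of it to $l=(l_1,\dots,l_s)$, and put $\sigma^\alpha(b)=b^{p^{\alpha\cdot l}}$ for $\alpha\in\mathbb Z^s$. Let $F_N$ be the algebraic closure of the compositum of the fields $\sigma^\alpha F$ with $\alpha\in[-N,N]^s$. Its transcendence degree over $\mathbb F_p$ is at most $(e+1)(2N+1)^s$. Define $L^\flat=[\bigcup_N F_N]$. It remains to bound the rank.

If the rank exceeds $e$, some $F_c$ contains $e+2$ elements $u_j$ whose valuations are finite and have $\mathbb Q$-independent limits. The valuations $p^{\alpha\cdot l}v(u_j)$ are then $\mathbb Q$-independent: in a relation, divide by the largest $p^{\alpha\cdot l}$ that occurs and take the limit. So the elements $\sigma^\alpha u_j$ are algebraically independent. This gives
$$(e+2)(2N+1)^s\le(e+1)(2N+2c+1)^s$$
for all $N$, which is false for large $N$. ∎

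## 3. The basic locus: proof of (A)

In this section $G$ means $G_{\mathbb Q_p}$.

### 3.1. Background

For $r>0$, the Gauss valuation on Witt vectors over $C^\flat$ or $\Omega^\flat$ is
$$v_r\Big(\sum[b_j]p^j\Big)=\inf_j\,\big(j+r\,v(b_j)\big).$$
It satisfies $v_r\circ\varphi=v_{pr}$. For a compact interval $I$, let $Y^I$ be the corresponding affinoid in the usual cover $Y$ of the Fargues–Fontaine curve, and let $B^I$ be its ring of functions. For $f\in B^I$, the function $r\mapsto v_r(f)$ is concave. Vector bundles on the curve are $\varphi$-equivariant bundles on $Y$. The untilt defines a point $\infty$ at radius $1$, with equation $\xi=p-[p^\flat]$.

We use the same objects over $R$. The norm on $B^I_R$ is the supremum of the norms over all $n$, and $B^I_\Omega$ is its separated completion for the limit of those norms.

*If $I_0$ lies in the interior of $I$, a bounded sequence in $B^I_C$ defines an element of $B^{I_0}_R$, and so has a limit in $B^{I_0}_\Omega$.* Indeed, suppose $j+r\,v(b_j)\ge-c$ at both endpoints of $I$. Then $j+r\,v(b_j)\to\infty$ on $I_0$ as $|j|\to\infty$, at a rate depending only on $c$, $I$ and $I_0$.

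For a subspace $\eta$ of $V\otimes C$, let $\mathcal E_\eta(V)\supset V\otimes\mathcal O$ be the bundle obtained by allowing a simple pole at $\infty$ in the directions $\eta$. The *Hodge subspace* is the image of $V\otimes\mathcal O$ in the fibre of $\mathcal E_\eta(V)$ at $\infty$. For $\eta\in\mathrm{Fl}$, the bundle comes from a $G$-bundle $\mathcal E_\eta$ [CS, §3]. All this works over $R$ and $\Omega$ too, compatibly with base change.

We need three standard facts. The base fields in them are complete and algebraically closed.

**(D1)** [FF, Fa] Semistable bundles are direct sums of copies of a standard bundle $\mathcal O(\lambda)$. Maps between semistable bundles of equal slope do not change under extension of the base field. Thus a semistable bundle over $\Omega$ has a *unique* descent to each intermediate field. For a reductive group $M$, every $M$-bundle is isomorphic to some $\mathcal E_b$ with $b\in M(K_0)$, and the classification does not depend on the base field.

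**(D2)** [SW1, Theorems A and B] A $p$-divisible group $H$ over $\mathcal O_L$ is equivalent to the pair consisting of $T_pH$ and its Hodge–Tate subspace $\eta$. The bundle $\mathcal E_\eta(V_pH)$ depends only on $H\bmod p$. The resulting functor on $p$-divisible groups over $\mathcal O_L/p$ is fully faithful up to isogeny.

**(D3)** [SW2, Theorems 14.4.1 and 17.5.2; BMS, §4.3] A $p$-divisible group over an integral perfectoid ring has a Dieudonné module $\mathbb M$ over $A_{\inf}$, compatible with base change. If $\Psi$ is its Frobenius matrix, then $\Psi^{-1}$ and $\varphi(\xi)\Psi$ are integral. Over $\mathcal O_C$,
$$T_pH\otimes A_{\inf}\subset\mathbb M\subset([\epsilon]-1)^{-1}\,T_pH\otimes A_{\inf},$$
where $\epsilon=(1,\zeta_p,\dots)$. This identifies $\mathbb M$ with $\mathcal E_\eta(V_pH)$ at radii $r\ge1$.

### 3.2. Generic Hodge–Tate periods

The next proof adapts the dimension count for Newton strata in [CS, §4.2].

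**Lemma 3.1.** *Let $M/\mathbb Q_p$ be reductive, and let $\eta$ be a generic point of a minuscule flag variety of $M$. Then $\mathcal E_\eta$ is basic.*

*Proof.* Let $e$ be the dimension of the flag variety, and let $L_1$ be the smallest intermediate field of definition of $\eta$. Choose $\beta:\mathcal E_\eta\cong\mathcal E_b$ over $L_1$.

Suppose $b$ is not basic. Then the adjoint bundle of $\mathcal E_b$ has a nilpotent summand of maximal slope $c/h>0$. In a complete algebraically closed extension $L_2$ of $L_1$, choose $\tau$ with $0<v(\tau)\notin v(L_1^\times)$. The series $\sum_{j\in\mathbb Z}p^{-cj}[\tau^{p^{hj}}]$ defines a section $s$ of that summand. Its Gauss valuation $v_1$ does not lie in $v(L_1^\times)$.

Regard $\exp(s)\beta$ as a modification from the trivial bundle to $\mathcal E_b$. Up to $M(\mathbb Q_p)$, it is determined by its Hodge filtration, which is a point of an $e$-dimensional flag variety. So it is defined over a complete algebraically closed field $L_3$, with $C\subset L_3\subset L_2$, of rank at most $e$.

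Its Hodge–Tate period is still $\eta$, so $L_1\subset L_3$. Hence the two fields have the same value group, and $s$ is defined over $L_3$. This is a contradiction. ∎

**Lemma 3.2.** *Every $y^0\in S^{\rm bas}$ has a neighbourhood $B$ with the following property. Let $y_n\in B$ have generic limit, and choose identifications $V_pA_{y_n}\cong V$ carrying $T_pA_{y_n}$ to a fixed lattice. Then the Hodge–Tate periods $\eta_n$ have generic limit in $\mathrm{Fl}$.*

*Proof.* The central Newton cocharacter gives a decomposition $V=\bigoplus V_\lambda$ into representations of $G$. Let $\mathscr S$ be the normalization of $\mathcal A$ in a model of $S$ over a finite extension of $K_0$. By Tate's extension theorem [Ta, Theorem 4], the projectors onto the $V_\lambda$ extend to quasi-endomorphisms of the $p$-divisible group over $\mathscr S$. Choose $B$ so that all its points agree with $y^0$ in $\mathscr S(\mathcal O_C/p)$.

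The Hodge–Tate period of $\bar y$ is $\bar\eta$. Suppose it is defined over an intermediate field $L$. By (D2), $A_{\bar y}[p^\infty]$ descends, with its polarization and projectors, to a group $H$ over $\mathcal O_L$.

Over $\mathcal O_\Omega/p$ we have an isomorphism $H\cong A_{y^0}[p^\infty]$ that respects the projectors. On bundles it is therefore a direct sum of isomorphisms of semistable bundles. By (D1), (D2) and faithful flatness, it descends to $\mathcal O_L/p$.

The Serre–Tate theorem now descends the polarized abelian variety $A_{\bar y}$ to $\mathcal O_L$. Since $\iota$ is finite, $\bar y\in S(L)$. So $L$ has rank at least $d$. ∎

### 3.3. Parabolic subgroups

Let $\mathsf A\subset P_\emptyset\subset G$ be a maximal split torus and a minimal parabolic subgroup. Call the roots in $\mathfrak g/\mathfrak p_\emptyset$ positive. For a set $J$ of simple roots, let $P_J=M_JN_J\supset P_\emptyset$ be the corresponding parabolic. Let $\mathsf A_J$ be the split centre of $M_J$, and put $\mathfrak a_J=X_*(\mathsf A_J)_{\mathbb R}$.

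In our conjugacy class, choose a cocharacter $\mu$ that commutes with $\mathsf A$ and has nonnegative weights on $\mathfrak g/\mathfrak p_\emptyset$. Let $\eta^0$ be its weight one space. The orbit $P_\emptyset\eta^0$ is open in $\mathrm{Fl}$.

For $\eta=u\eta^0$ in this orbit, put $\eta_J=u_J\eta^0$, where $u_J$ is the image of $u$ in $M_J$. This defines a dominant map to the flag variety $M_J\eta^0$ of $M_J$.

Concretely, $\eta_J$ is an associated graded of $\eta$. Decompose $V=\bigoplus V_\chi$ under $\mathsf A_J$, and write $\chi'\le\chi$ if $\chi-\chi'$ is a sum of positive roots. The subspaces $V_{\le\chi}$ and $V_{<\chi}$ are $P_J$-stable. The cocharacter $u\mu u^{-1}$ acts on every $P_J$-subquotient of $V$. So $\mathcal E_\eta(-)$ is exact on such subquotients, also in families over the open orbit, and
$$\mathcal E_{\eta_J}(V_\chi)=\mathcal E_\eta(V_{\le\chi}/V_{<\chi}).$$

Define $\nu_J\in\mathfrak a_J$ by requiring $\langle\psi,\nu_J\rangle=\langle\psi,\mu\rangle$ for all $\mathbb Q_p$-rational characters $\psi$ of $M_J$. Taking for $\psi$ the determinants of the weight spaces of $\mathsf A_J$ in $V$ and in $\mathfrak g$ gives three facts.

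* If $\mathcal E_{\eta_J}$ is a basic $M_J$-bundle, then $\mathcal E_{\eta_J}(V_\chi)$ is semistable of slope $\langle\chi,\nu_J\rangle$.
* We have $\langle\alpha,\nu_J\rangle\ge0$ for every positive root $\alpha$.
* If $\nu_J$ is central in $G$, then $\mu$ centralizes $N_J$, and hence $\eta_J=\eta$.

Call $a\in{}^*\mathfrak a_J$ *$J$-deep* if $\langle\alpha,a\rangle$ is positive infinite for every simple root $\alpha\notin J$.

### 3.4. Setting up the induction

Suppose (A) fails. Choose $y_n\in\mathrm{HO}(Z)$ with generic limit in a neighbourhood as in Lemma 3.2. Choose Hecke translates $x_n\in Z$ of the $y_n$. Their Tate modules are lattices in $V$ that differ by elements of $G(\mathbb Q_p)$.

By the Cartan decomposition, every element of $G(\mathbb Q_p)$ is $k_1a(p)k_2$, with $a$ dominant and $k_1,k_2$ in a fixed compact set. Absorb $k_1$ into the identification with $V$. A compact set moves a lattice to only finitely many lattices. So for almost all $n$,
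$$T_pA_{y_n}=\mathsf T',\qquad T_pA_{x_n}=a_{0,n}(p)\,\mathsf T'',$$
with fixed lattices $\mathsf T'$ and $\mathsf T''$. After absorbing a constant cocharacter into $\mathsf T''$, we may assume that $a_0$ is $J_0$-deep for some $J_0$.

Let $\eta\in\mathrm{Fl}(R)$ be the common Hodge–Tate period of $x$ and $y$. By Lemma 3.2, $\bar\eta$ is generic. We may therefore assume that $\eta$ is an $R$-point of the open orbit. Each $\bar\eta_J$ is generic, so **each $\mathcal E_{\bar\eta_J}$ is a basic $M_J$-bundle** by Lemma 3.1.

With respect to $\mathsf T''$, the period of $x$ is $a_0(p)^{-1}\eta$. Conjugation by $a_0(p)^{-1}$ fixes $M_{J_0}$ and contracts $N_{J_0}$. Hence
$$\bar\eta_{J_0}\ \text{is the Hodge–Tate period of }\bar x.\tag{1}$$

Put $I=[1,p^2]$ and $\mathcal E=\mathcal E_\eta(V)$. A *$J$-adapted basis* $\mathbf f=(f_i)$ of $\mathcal E$ on $Y^I_R$ is one obtained by lifting bases of the bundles $\mathcal E_{\eta_J}(V_\chi)$ to $\mathcal E_\eta(V_{\le\chi})$. Write $\chi_i$ for the weight of $f_i$. Such bases exist: approximate bases over $\Omega$, and restrict to almost all $n$.

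Let $\mathbf e$ be a basis of the Dieudonné module of $A_x[p^\infty]$, with $\varphi\mathbf e=\mathbf e\Psi$. For each $n$ and each $r\in I$, we compare two additive norms on the sections of $\mathcal E$ over $Y^I$:
$$\sum b_i\,\varphi^m(e_i)\longmapsto\min_i v_r(b_i),\qquad\quad \sum b_if_i\longmapsto\min_i\big(v_r(b_i)-\langle\chi_i,a\rangle\big).\tag{2}$$
Here $m\in{}^*\mathbb N$ and $a\in{}^*\mathfrak a_J$. The *distance* between two additive norms is the supremum of the absolute value of their difference. Say that $m$ *matches* $a$ if the distance between the norms (2) is bounded independently of $n$ and $r$.

For $J$-deep $a$, this does not depend on the adapted basis. Indeed, the transition matrices and their inverses are bounded and block triangular.

The same reasoning applies to a weight basis of $V$, which is adapted after inverting $[\epsilon]-1$. The inclusions in (D3) therefore show that
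$$0\ \text{matches}\ a_0.\tag{3}$$

**Proposition 3.3.** *Suppose that $m$ matches a $J$-deep element $a$, and that $\nu_J$ is not central in $G$. Then there are a set $J'\supsetneq J$, a $J'$-deep element $a'$, and an infinite $m'$ matching $a'$, with the following property. If $\bar\eta_J$ is defined over an intermediate field $L$, and $\rho_{m'}(x)$ is defined over $L^\flat$, then $\bar\eta_{J'}$ is defined over $L$.*

*Proof of (A), assuming the proposition.* Start from (3) and apply the proposition repeatedly. After finitely many steps we obtain $J_0\subsetneq\dots\subsetneq J_k$ and $m_1,\dots,m_k$, with $\nu_{J_k}$ central. Take $L$ as in Lemma 2.1.

By (1), $\bar\eta_{J_0}$ is defined over $L$. By induction, so is $\bar\eta_{J_k}=\bar\eta$. Since $\bar\eta$ is generic, $d\le\operatorname{rank}L\le\dim Z$. This is a contradiction. ∎

### 3.5. Proof of Proposition 3.3

Write $\nu=\nu_J$ and $a(j)=a-j\nu$.

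**Step 1: Frobenius moves the weights by $-\nu$.** For a $J$-adapted basis, write $\varphi\mathbf f=\mathbf f\Phi$ on $Y^{[1,p]}$. The matrix $\Phi$ is bounded, and $\Phi_{ii'}=0$ unless $\chi_i\le\chi_{i'}$.

Over $\Omega$, each graded piece is a sum of copies of $\mathcal O(\lambda)$, with $\lambda=\langle\chi,\nu\rangle$. The standard basis of $\mathcal O(\lambda)$ can be given rational weights for which $\varphi$ lowers the norm by exactly $\lambda$. Add these fixed weights to the second norm in (2); this changes it by a bounded amount. Choose $\mathbf f$ so that its graded pieces closely approximate the standard bases.

There is then a real constant $c$ with the following property. Suppose that $\langle\alpha,a(j)\rangle\ge c$ for all simple roots $\alpha\notin J$. Then $\Phi$ is an isometry from the weights $a(j)$ to the weights $a(j+1)$, at every $r\in[1,p]$. Indeed, the standard block diagonal matrix is such an isometry. The approximation error and the off-diagonal blocks are strictly smaller in operator norm.

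Let $l$ be the largest $j$ satisfying these inequalities. It exists because $\nu$ is dominant and not central, and it is infinite. Put
$$m'=m+l,\qquad J'=\{\alpha\text{ simple}:\langle\alpha,a(l)\rangle\text{ is finite}\}.$$
By maximality of $l$, we have $J'\supsetneq J$. Choose a $J'$-deep element $a'$ at finite distance from $a(l)$.

**Step 2: the error stays bounded.** Write $\varphi^{m+j}\mathbf e=\mathbf f\,U_j$ on $Y^I$. Then
$$U_{j+1}=\Phi\,\varphi(U_j)\ \text{ on }Y^{[1,p]},\qquad U_{j+1}=U_j\,\varphi^{m+j}(\Psi)\ \text{ on }Y^I.\tag{4}$$

Fix $n$. For $0\le j\le l$, let $\delta_j(r)$ be the distance between the norms (2) for $m+j$ and $a(j)$. It is a maximum of functions of the form $\text{constant}-v_r(u)$, where $u$ is an entry of $U_j$ or $U_j^{-1}$. So it is convex in $r$.

The first equation in (4) and Step 1 give $\delta_{j+1}(r)=\delta_j(pr)$ for $r\in[1,p]$. Hence $\delta(p^jr)=\delta_j(r)$ defines a single function on $[1,p^{l+2}]$. It is convex, because the intervals $p^jI$ overlap.

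The second equation in (4) and (D3) give $\delta(pr)\le\delta(r)+1$. For $r\le p^{l+1}$, convexity now gives
$$\delta(r)-\delta(1)\le\frac{r-1}{pr-r}\,\big(\delta(pr)-\delta(r)\big)\le1.$$
One more use of $\delta(pr)\le\delta(r)+1$ yields
$$\delta_j(r)\le\delta_0(1)+2\qquad(0\le j\le l,\ r\in I).\tag{5}$$
The right side is bounded independently of $n$, because $m$ matches $a$. The basis $\mathbf f$ is also $J'$-adapted. So $m'$ matches $a'$.

**Step 3: the limit at time $m'$.** Let $\Pi$ be the diagonal matrix with entries $p^{\lfloor\langle\chi_i,a'\rangle\rfloor}$. Fix an interval $I_0$ in the interior of $I$ whose endpoints have ratio greater than $p$.

For each ordinary integer $j\ge0$, the bound (5) shows that $\Pi^{-1}U_{l-j}$ and its inverse are bounded on $Y^I$. They therefore have limits over $B_\Omega^{I_0}$.

The limit of $\Pi^{-1}\Phi\Pi$ is the block diagonal part of $\bar\Phi$, for the blocks defined by $J'$. This is the Frobenius matrix of
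$$\mathcal G=\mathcal E_{\bar\eta_{J'}}(V)$$
in the basis $\bar{\mathbf f}$ induced by $\mathbf f$.

By base change in (D3), the limit of $\varphi^{m'}(\Psi)$ is the Frobenius matrix of the Dieudonné module $\mathbb M'$ at the point $\rho_{m'}(x)$, in a basis $\mathbf e'$.

Now pass to the limit in (4). The limit of $\Pi^{-1}U_l$ identifies $\mathcal G$ with the bundle associated with $\mathbb M'$. The limit of $\Pi^{-1}U_{l-j}$ expresses $\varphi^{-j}\mathbf e'$ in terms of $\bar{\mathbf f}$.

Let $L$ be as in the proposition. Then $\mathbb M'$ descends to $W(\mathcal O_{L^\flat})$, and this gives a descent of $\mathcal G$ to $L$.

**Step 4: a filtration descends.** Filter $V$ by the subspaces $V^{\le\kappa}$ on which $\nu$ has weights at most $\kappa$. Put $\mathcal G^{\le\kappa}=\mathcal E_{\bar\eta_{J'}}(V^{\le\kappa})$. This subbundle is spanned by the $\bar f_i$ with $\langle\chi_i,\nu\rangle\le\kappa$.

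Fix $r\in I_0$. Let $w_j$ be the additive norm at radius $r$ for which $\varphi^{-j}\mathbf e'$ is orthonormal. It depends only on $\mathbb M'$. Since $a(l-j)=a'+j\nu+O(1)$, the limit of (5) reads
$$w_j\Big(\sum b_i\bar f_i\Big)=\min_i\big(v_r(b_i)-j\langle\chi_i,\nu\rangle\big)+O(1),$$
uniformly in $j$. Therefore, on $Y^{I_0}$,
$$\mathcal G^{\le\kappa}=\{s:\ w_j(s)+j\kappa\text{ is bounded below as }j\to\infty\}.$$
This is a form of de Jong's reverse slope filtration [dJ].

The description depends only on $\mathbb M'$, and it remains valid after any extension of $\Omega^\flat$. So the two pullbacks of $\mathcal G^{\le\kappa}$ to the curve over $\operatorname{Spa}\Omega^\flat\times_{\operatorname{Spa}L^\flat}\operatorname{Spa}\Omega^\flat$ agree at every geometric point, and hence agree. By v-descent of vector bundles [SW2, Proposition 19.5.3], the filtration descends to $L$.

Decompose $\mathcal G=\bigoplus\mathcal G_\lambda$ according to the weights of $\nu_{J'}$. The $\mathcal G_\lambda$ are semistable of slope $\lambda$, so they are the Harder–Narasimhan graded pieces of $\mathcal G$. The Harder–Narasimhan filtration also descends to $L$. Thus the filtration induced on each $\mathcal G_\lambda$ is $L$-rational for the unique descent of $\mathcal G_\lambda$ given by (D1).

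**Step 5: recovering the period.** Put $M=M_{J'}$, and choose an isomorphism of $M$-bundles $\mathcal E_{\bar\eta_{J'}}\cong\mathcal E_b$. From now on, give $\mathcal G$ the $L$-structure coming from $\mathcal E_b$. The summands $\mathcal G_\lambda$ are $L$-rational, so by Step 4 the filtration $\mathcal G^{\le\kappa}$ is $L$-rational.

Each bundle $\operatorname{gr}^\kappa\mathcal G_\lambda$ is a semistable summand of $\mathcal E_{\bar\eta_J}(V)$. By (D1), its $L$-structure as a subquotient of $\mathcal G$ agrees with the one coming from the $L$-point $\bar\eta_J$. So its Hodge subspace is $L$-rational.

Write $\bar\eta_{J'}=u\eta^0$ with $u\in(P_\emptyset\cap M)(\Omega)$, and lift $u$ to $\tilde u$ over $B_{\rm dR}^+$. Trivialize the fibre of $\mathcal G$ at $\infty$ by $\tilde u\,\mu(\xi)^{-1}$. In this trivialization the filtration is $V^{\le\kappa}\otimes\Omega$, and the Hodge subspace is the weight zero space of $\mu$.

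That space is stable under $\nu$. It is also stable under $N_J$, because $\mu$ has nonpositive weights on $\operatorname{Lie}N_J$. The cocharacters of $M$ that split the filtration are conjugates of $\nu$ under $N_J\cap M$. So the Hodge subspace is stable under every such splitting.

Since the filtration is $L$-rational, we can choose an $L$-rational splitting. The Hodge subspace of $\mathcal G$ is then the direct sum of its graded pieces, and so it is $L$-rational.

It follows that the subsheaf $V\otimes\mathcal O\subset\mathcal G$ is defined over $L$. By (D1), so are its global sections $V$. Hence $\bar\eta_{J'}$ is defined over $L$. ∎

## 4. The ordinary locus: proof of (B)

Put $D=\dim\mathcal A_C$. An ordinary residue disc of $\mathcal A$ has Serre–Tate coordinates $q_1,\dots,q_D$. By their functoriality [Ka], the space
$$\Lambda(x)=\sum_i\mathbb Q_p\log q_i(x)\subset C$$
is an isogeny invariant.

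For $y\in S^{\rm ord}$ we have $\dim\Lambda(y)\le d$. This is part of Noot's linearity theorem [No]; here is a direct argument. Suppose first that $y$ is defined over a finite extension $K$ of $K_0$. The Galois group of $K(\mu_{p^\infty})$ acts on $V$ through the unipotent radical of the Hodge–Tate parabolic, which has dimension $d$. The matrix entries of this action are the Kummer cocycles of the $q_i$. The Kummer map $(1+\mathfrak m_K)\otimes\mathbb Q\to H^1(K(\mu_{p^\infty}),\mathbb Q_p(1))$ is injective, so the bound follows. Such points $y$ are dense, and the bound is a closed condition because Grassmannians over $\mathbb Q_p$ are compact.

We also need a compactness lemma.

**Lemma 4.1.** *Let $\mathcal B$ be a $\mathbb Q_p$-Banach space and $F\in\mathcal B\langle\beta_1,\dots,\beta_k\rangle$. Suppose $b_n\in\mathbb Z_p^k$ and $F(b_n)\ne0$. Then there are $c_n\in\mathbb Q_p^\times$ such that $F(b_n)/c_n$ has a nonzero limit in $\mathcal B$.*

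*Proof.* Identify $\mathcal B$ with a space of null families over $\mathbb Q_p$. The coordinates of $F$ generate an ideal of $\mathbb Q_p\langle\beta\rangle$. This ideal is closed, and is generated by finitely many coordinates $F_1,\dots,F_s$. By the open mapping theorem, $F=\sum F_iH_i$ with $H_i\in\mathcal B\langle\beta\rangle$.

Let $c_n$ be the largest of the $F_i(b_n)$. The limit exists because $\mathbb Z_p$ is compact, and one of its coordinates is $1$. ∎

Suppose (B) fails. Then $\mathrm{HO}(Z)$ is dense in a polydisc on which $d$ of the functions $\log q_i$ are coordinates. Multiply these by a power of $p$ to obtain functions $\ell_1,\dots,\ell_d$ of valuation at least $2$.

Choose $y_n\in\mathrm{HO}(Z)$ such that $\ell=(\ell_j(y_n))$ has generic limit $\bar\ell\in\Omega^d$. The $\bar\ell_j$ are $\mathbb Q_p$-independent, so the $\ell_j(y_n)$ are too, for almost all $n$. Let $x_n\in Z$ be a Hecke translate of $y_n$. By the dimension bound,
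$$\ell_1(y_n),\dots,\ell_d(y_n)\ \text{ is a basis of }\Lambda(x_n).\tag{6}$$

**Step 1: coordinates that are uniform in $n$.** Choose an affine open $\operatorname{Spec}\mathcal R_1\subset\mathcal A$ whose special fibre is ordinary and contains almost all the reductions of the $x_n$. The smallest closed subset containing almost all these reductions is irreducible. Let $\mathcal R$ be the absolute integral closure of its coordinate ring.

Lift the reductions to points $z_n:\mathcal R\to\overline{\mathbb F}_p$. A nonzero element of $\mathcal R$ divides a nonzero element of the coordinate ring. So it is nonzero at almost all $z_n$.

Over $\mathcal R$, the polarized $p$-divisible group is $\mu_{p^\infty}^g\times(\mathbb Q_p/\mathbb Z_p)^g$. Serre–Tate theory therefore gives a homomorphism
$$\mathcal R_1\to W(\mathcal R)[[t_1,\dots,t_D]],\qquad t_i=q_i-1,$$
which specializes at each $z_n$ to the Serre–Tate expansion. For a power series $f$, write $f(x)$ for the sequence of its values at $(z_n,t(x_n))$.

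**Step 2: separating the speeds.** For $\lambda\in\mathbb Z_p^D$, put $w(\lambda)=v(q^\lambda(x)-1)$. This function is ultrametric, and $w(p\lambda)=p\,w(\lambda)$ when $w(\lambda)$ is infinitesimal. Hence, for each $m\ge0$, the $\lambda$ for which $p^mw(\lambda)$ is not infinitesimal form a saturated submodule.

These submodules form a finite chain $X_0\subsetneq\dots\subsetneq X_k=\mathbb Z_p^D$, where $X_0$ corresponds to $m=0$. There are infinite integers $m_1<\dots<m_k$, with infinite differences, such that $p^{m_s}w(\lambda)$ has a finite nonzero limit for $\lambda\in X_s\setminus X_{s-1}$.

Change the coordinates $q_i$ by an element of $\mathrm{GL}_D(\mathbb Z_p)$ so that they are adapted to this chain. The variables then fall into blocks $t^{(0)},\dots,t^{(k)}$, of sizes $d_0,\dots,d_k$.

**Step 3: each block is independent.** *For $s\ge1$, the entries of $u=\rho_{m_s}(t^{(s)}(x))$ generate over $\mathbb F_p$ a field whose value group has rational rank $d_s$.*

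We use the exact sequence of $\mathbb Q_p$-vector spaces
$$0\to\epsilon^{\mathbb Q_p}\to1+\mathfrak m_{C^\flat}\xrightarrow{\ \log\circ\,\sharp\ }C\to0.$$
Put $Q_0=\epsilon$, and choose sequences $Q_j$ in $1+\mathfrak m_{C^\flat}$ with $Q_j^\sharp=\exp\ell_j$. Then $v(Q_j-1)\ge1$.

Let $F$ be the completed algebraic closure of $\mathbb F_p(\bar Q_0,\dots,\bar Q_d)$. It contains $C^\flat$, and its untilt contains $\bar\ell$. So its value group has rational rank $d+1$. Any basis of the $\mathbb Q_p$-span of the $\bar Q_j$ generates the same field $F$. By (A1), the $\bar Q_j$ are therefore $\mathbb Q_p$-independent, and any $e$ independent elements of their span generate a field of rational rank $e$.

It remains to show that the $1+u_i$ are independent elements of this span. Let $\lambda\in X_s\setminus X_{s-1}$. By (6), we can write $q^\lambda(x)=(\prod Q_j^{a_j})^\sharp$ with $a\in{}^*\mathbb Q_p^{d+1}$.

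The vector $p^{m_s}a$ is bounded. Otherwise $p^ma$ would be primitive for some $m$ with $m-m_s$ positive infinite. Independence of the $\bar Q_j$ would then give $\rho_m(q^\lambda(x))\ne1$, although $p^mw(\lambda)$ is infinite.

So $\rho_{m_s}(q^\lambda(x))$ lies in the span. It is not $1$, because $p^{m_s}w(\lambda)$ is finite. This holds for every $\lambda\in X_s\setminus X_{s-1}$, which proves the assertion.

**Step 4: the blocks are jointly independent.** *If $s\ge1$ and $f\in W(\mathcal R)[[t^{(s)},\dots,t^{(k)}]]$ is nonzero modulo $p$, then $p^{m_s}v(f(x))$ is finite.*

We use descending induction on $s$. It starts from Step 1, which gives $v(f(x))=0$ for $f\in W(\mathcal R)$ nonzero modulo $p$.

Write $f=\sum f_\alpha\,(t^{(s)})^\alpha$. By induction, evaluation at $x$ followed by $\rho_{m_s}$ has kernel $(p)$ on $W(\mathcal R)[[t^{(s+1)},\dots,t^{(k)}]]$, and its nonzero values have valuation $0$. These values therefore generate a trivially valued field. So $\rho_{m_s}(f(x))$ is the value at $u$ of a nonzero power series over that field. It is nonzero by Step 3 and (A2), as required.

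Now put $t'=(t^{(1)},\dots,t^{(k)})$. We have shown that $f\mapsto\overline{f(x)}$ is an isometry on $W(\mathcal R)[[t']][1/p]$ for the Gauss norm. It extends to an isometry
$$\mathcal V:=W(\mathcal R)[[t']][1/p]\ \widehat\otimes_{K_0}\,C\hookrightarrow\Omega,$$
because every finite-dimensional $K_0$-subspace of $C$ has a basis whose valuations are distinct modulo $\mathbb Z$. The completed fraction field $E$ of the image has value group $\mathbb Q$.

**Step 5: the remaining block.** For a coordinate $q_i$ in block $0$, the sequence $\log q_i(x)$ is bounded. By (6) and the independence of the $\bar\ell_j$, there is an ordinary integer $N\ge0$ with
$$\log q_i(x)=p^{-N}\sum_jb_{ij}\ell_j,\qquad b_{ij}\in{}^*\mathbb Z_p.$$
Choose $\tau_j$ with $(1+\tau_j)^{p^N}=\exp\ell_j$. Then $v(\tau_j)\ge p^{-N}$, the point $\bar\tau\in\Omega^d$ is generic, and
$$q_i(x)=\zeta_i\prod_j(1+\tau_j)^{b_{ij}}\tag{7}$$
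for some roots of unity $\zeta_i$. Since $v(\zeta_i-1)$ is not infinitesimal, $\zeta_i$ is the same for almost all $n$.

Let $\mathcal B$ be the Banach algebra of power series in $d$ variables over $\mathcal V$ that converge on the polydisc $v\ge p^{-N}$. For $f\in\mathcal R_1\otimes C$ and a matrix $b$ over $\mathbb Z_p$, substitute (7), with $\tau$ regarded as a variable, into the expansion of $f$. This gives $f_b\in\mathcal B$. The map $b\mapsto f_b$ is locally analytic, because $(1+\tau)^{p^M\beta}=\exp(\beta p^M\log(1+\tau))$ for large $M$.

By (6), $\operatorname{rank}(b_n)+d_1+\dots+d_k\ge d$. So the map from the $(t',\tau)$-space to the residue disc of $x_n$ has differential of rank at least $d$. Its image is therefore not contained in $Z$. Hence one of finitely many generators $f$ of the ideal of $Z$ has $f_{b_n}\ne0$ for almost all $n$.

Apply Lemma 4.1 near $\lim b_n$. Suitable multiples of the $f_{b_n}$ converge to some nonzero $\phi\in\mathcal B$. Each $f_{b_n}$ vanishes at $(z_n,t'(x_n),\tau_n)$, because $x_n\in Z$, and these evaluation maps have norm at most $1$.

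So the image of $\phi$ under $\mathcal V\hookrightarrow E$ is a nonzero convergent power series over $E$ that vanishes at $\bar\tau$. But $E$ has value group $\mathbb Q$ and $\bar\tau$ is generic. This contradicts (A2). ∎

## 5. Prime-to-$p$ orbits: proof of (C)

**Step 1: an integral flow.** Let $\overline{\mathcal A}$ be a smooth projective toroidal compactification over $W$. We use the following facts from [FC, Chapters IV, VI, VII] and [La]. The de Rham bundle has a canonical extension $\mathcal H$ to $\overline{\mathcal A}$. It carries a perfect pairing, a Hodge subbundle $\omega$, and a logarithmic connection with nilpotent residues. The Kodaira–Spencer map $\operatorname{Sym}^2\omega\to\Omega^1(\log)$ is an isomorphism.

Let $\mathcal Q\to\overline{\mathcal A}$ be the bundle of symplectic similitude frames of $\mathcal H$ adapted to $\omega$. By Kodaira–Spencer, the connection form identifies the logarithmic tangent bundle of $\mathcal Q$ with $\mathfrak{gsp}_{2g}\otimes\mathcal O$.

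Take a basis of the abelian nilradical opposite to the Siegel parabolic. It gives vector fields $\partial_1,\dots,\partial_D$ on $\mathcal Q$, which commute because the connection is flat. For $z\in\mathcal Q(\mathcal O_C)$ and $s\in(p^2\mathcal O_C)^D$, define $z\oplus s$ by
$$f(z\oplus s)=\sum_\alpha(\partial^\alpha f)(z)\,s^\alpha/\alpha!\,.$$
This is a group action. It preserves the reduction of $z$, and it preserves the boundary. If the generic fibre of $z$ is off the boundary, then $s\mapsto z\oplus s$ projects to a local chart of $\mathcal A_C$ at $s=0$.

A prime-to-$p$ Hecke correspondence transports frames and preserves the $\partial_i$. It also preserves integrality of frames. To see this, extend both of its projections to a smooth toroidal compactification of the correspondence. The two pullbacks of $\mathcal H$ agree off the boundary. They agree in characteristic zero by uniqueness of Deligne's canonical extension. So they agree outside codimension two, and hence everywhere.

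Consequently, *if $z$ and $z'$ are related by such a correspondence, then so are $z\oplus s$ and $z'\oplus s$*. This holds for small $s$ because the $\partial_i$ are preserved, and then for all $s$ by analytic continuation.

**Step 2: tame base points.** Given a nonempty open subset of $S(C)$, choose in it a point $y^0$ defined over a finite extension $K$ of $K_0$. Choose a frame $z^0\in\mathcal Q(\mathcal O_K)$ above it. Take a small $K$-analytic chart around $y^0$, with coordinates $\tau\in\mathcal O_C^d$, on which $\iota$ is the projection of $z^0\oplus s(\tau)$ with $s\in p^2\mathcal O_K\langle\tau\rangle^D$.

Because of the level structure, $A_{y^0}$ is semistable over $K$. So its prime-to-$p$ torsion is tamely ramified. All prime-to-$p$ translates of $z^0$ are therefore defined over the completion $E$ of the maximal tame extension of $K$.

Suppose the point with coordinates $\tau$ lies in $\mathrm{HO}^p(Z)$. By Step 1, there is a translate $z\in\mathcal Q(\mathcal O_E)$ of $z^0$ such that $z\oplus s(\tau)$ lies over $Z$. We now find an open set of $\tau$ for which this is impossible.

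**Step 3: uniform bounds.** Cover $\mathcal Q$ by finitely many affine opens, and consider one containing $z$. Let $f_i$ generate the ideal of the closure of the preimage of $Z$. Write $f_i=\sum_jc_jf_{ij}$, where the $c_j\in C$ are linearly independent over $E$ and the $f_{ij}$ are defined over $E$. Expand
$$f_{ij}(z\oplus s(\tau))=\sum_\alpha F_{ij\alpha}(z)\,\tau^\alpha,\qquad f_i(z\oplus s(\tau))=\sum_\alpha a_{i\alpha}\,\tau^\alpha.$$

The $F_{ij\alpha}$ form a bounded family in an affinoid algebra over $E$. The ideal they generate is generated by those with $|\alpha|\le n_0$, for some $n_0$. By the open mapping theorem, the others are combinations of these with uniformly bounded coefficients.

For $u_j\in E$, the difference $v(\sum c_ju_j)-\min v(u_j)$ is bounded, by equivalence of norms. This has two consequences, with constants $c$ and $M$ independent of $z$ and of the affine open.

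1. We have $v(a_{i\alpha})\ge w-c$ for all $i$ and $\alpha$, where $w=\min_{i,\,|\alpha|\le n_0}v(a_{i\alpha})$.
2. Every nonzero $a_{i\alpha}$ has valuation in $\Gamma=p^{-M}\mathbb Z_{(p)}$. Indeed, replacing the $c_j$ by sufficiently close algebraic numbers does not change any $v(\sum c_ju_j)$.

Moreover $w<\infty$. Otherwise all the series would vanish, and a $d$-dimensional polydisc would immerse into $Z$.

**Step 4: an open set that is missed.** Choose $M'$ with $p^{M'}>2n_0+c$. Consider the nonempty open set
$$v(\tau_l)=1+p^{-M-lM'}\qquad(l=1,\dots,d).$$
Take an index $i$ attaining $w$. On this set, some term of $\sum a_{i\alpha}\tau^\alpha$ has valuation at most $w+2n_0$. Every term with $|\alpha|>2n_0+c$ has larger valuation. The remaining nonzero terms have valuations that are pairwise distinct modulo $\Gamma$.

So the sum is nonzero for every possible $z$, and this open set misses $\mathrm{HO}^p(Z)$. ∎
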